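\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype,enumitem}
\setlist{topsep=3pt,itemsep=2pt,parsep=0pt}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{procedure}[1]
  {\par\medskip\hrule\smallskip\noindent\textbf{#1}\par\nobreak\smallskip}
  {\par\smallskip\hrule\medskip}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\poly}{poly}
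\newcommand{\Count}{\textnormal{\scshape Count}}
\newcommand{\Propose}{\textnormal{\scshape Propose}}
\newcommand{\Evaluate}{\textnormal{\scshape Evaluate}}
\newcommand{\Recip}{\textnormal{\scshape Reciprocal}}
\newcommand{\Exact}{\textnormal{\scshape Exact}}

\title{\bf Perfect Sampling from Approximate Counting\\via Bernoulli Factories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that randomized approximate counting is enough for exact sampling. For a self-reducible
problem with solutions of length $n$, the reduction of Jerrum, Valiant, and Vazirani turns a
randomized counter into an almost uniform sampler. We give a Bernoulli factory that turns it, as a
black box, into an \emph{exactly} uniform one. The factory makes $O(n\log n)$ calls in expectation,
the same order as the approximate reduction, and the number of calls has an exponential tail. It
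also applies when the weights are known only through coins: for perfect matchings, matroid bases,
and every other family that can be counted approximately, we sample product-weight and softmax
distributions exactly in polynomial time. The number of calls is optimal up to the logarithm, and
no black-box reduction can run in bounded time or do without self-reducibility. Finally, a factory
for the maximum-entropy distribution over bipartite matchings needs exponentially many coins.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{Bernoulli factory} flips coins whose biases it does not know and produces an output whose
law is a prescribed function of those biases, with no error. Keane and O'Brien \cite{KO1994}
determined which functions of one bias can be produced, and Nacu and Peres \cite{NP2005} determined
which can be produced quickly. Niazadeh, Paes Leme, and Schneider \cite{NPS2023} asked for factories
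whose output is a combinatorial object, namely a vertex of a polytope whose mean is the vector of
biases. Paes Leme and Niazadeh \cite{PN2026} recently made such factories efficient: their number of
flips is polynomial in the dimension and in the inverse distance of the biases from $0$ and $1$.
Their factory fixes the marginals of the output and leaves its distribution open. They note in
particular that no product-weight or maximum-entropy property is claimed.

To prescribe the whole distribution, a factory must meet exponentially many constraints exactly.
The general tool for this is the Bernoulli race \cite{DHKN2021}, which proposes a uniform outcome
and accepts it with probability equal to its weight. On a family such as perfect matchings it takes
exponential time. A faster algorithm has to steer its proposals with estimates of the biases, and
every estimate is wrong with positive probability.

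\medskip
The same obstacle is present in one of the basic theorems about sampling. Jerrum, Valiant, and
Vazirani \cite{JVV1986} build a solution of a self-reducible problem one bit at a time, choose each
bit according to approximate counts, and finish with a rejection step. If the counter is
\emph{deterministic}, the result is exactly uniform. If the counter is \emph{randomized}, as most
counters are, the result is only almost uniform, because a wrong answer can hide part of the
solution set. Repetition makes wrong answers rare, but it does not eliminate them.

In this paper we remove the obstacle in both settings. We treat the randomized counter as a coin of
unknown bias. The mass that a solution loses to the counter's mistakes cannot be computed
efficiently, but we arrange for it to be the bias of a coin that can be \emph{flipped}, and a scalar
factory then divides it out.

\subsection{Our results}\label{sec:results}

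Let $w:\{0,1\}^n\to\R_{\ge0}$ be a weight function with total weight $Z\in[1,2^J]$, where $J$ is
known. For uniform sampling from a nonempty set, $J=n$. A \emph{counter} takes a prefix and an
accuracy $\varepsilon$, and with probability at least $\frac34$ returns the total weight of the
strings with that prefix up to a factor $1\pm\varepsilon$. Its other answers are arbitrary.

\paragraph{Perfect sampling from approximate counting.} Given a counter and the ability to evaluate
$w$, our algorithm outputs each $v$ with probability exactly $w(v)/Z$. In expectation it makes
\[
   O(n\log n)\ \text{ calls with accuracy }\frac1{4n}
   \qquad\text{and}\qquad
   O(J\log J)\ \text{ calls with accuracy }\frac12 ,
\]
and both counts have exponential tails (Theorem~\ref{thm:counter}). For uniform sampling this is,
up to a constant factor, what the reduction of \cite{JVV1986} spends to reach a constant error. It
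follows that for self-reducible problems, approximate counting, approximate sampling, and perfect
sampling are equivalent (Corollary~\ref{cor:equiv}). For instance, there are perfect samplers for
the perfect matchings of a general graph and for the words of a given length accepted by a
nondeterministic automaton.

These results come from a general form of rejection sampling (Theorem~\ref{thm:main}). The
classical method needs an envelope that dominates the target everywhere and with certainty. Ours
needs a \emph{random} envelope that dominates it at each fixed point with probability $\frac78$.
The theorem also gives exactly uniform satisfying assignments from a SAT solver and random parity
constraints (Corollary~\ref{cor:sat}).

\paragraph{Factories for Gibbs distributions.} Let $\cF\subseteq\{0,1\}^d$ be a family whose
weighted counts can be approximated in polynomial time. From coins of unknown biases
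$x_1,\dots,x_d$ we sample $v\in\cF$ with probability exactly proportional to
\[
   \prod_{i}x_i^{v_i}
   \qquad\text{or to}\qquad
   \exp\bigl(\lambda\langle x,v\rangle\bigr).
\]
The cost is $\poly(d,1/\delta)$ in the first case, given a bound $\delta\le\min_ix_i$, and
$\poly(d,\lambda)$ in the second, with no promise on $x$ (Theorem~\ref{thm:gibbs}). The family need
not be the vertex set of an affine slice of the cube, which is the condition required in
\cite{NPS2023}.

\paragraph{Limits.} Our sampler has no deterministic time bound, and this is unavoidable: a
black-box reduction with such a bound needs $\Omega(2^n)$ calls, even if it may give up half of the
time. In expectation, $\Omega(n+J)$ calls are necessary whenever $J\le2^n$
(Theorem~\ref{thm:calls}). Self-reducibility cannot be dropped either, since making an arbitrarily
accurate black-box sampler exact takes $\Omega(2^{n/2})$ calls (Theorem~\ref{thm:noself}). Lastly,
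the maximum-entropy property left open in \cite{PN2026} is unattainable with polynomially many
coins. For the perfect matchings of a cubic bipartite graph, it can require exponentially many
flips at a point whose coordinates all lie in $[\frac14,\frac12]$ (Theorem~\ref{thm:maxent}).

\subsection{Related work}

\paragraph{Perfect sampling.} Most perfect samplers use the structure of a particular problem, as
in coupling from the past \cite{PW1996} and partial rejection sampling \cite{GJL2019}. The closest
general result is due to G\"obel, Liu, Manurangsi, and Pappik \cite{GLMP2024}. They make a very
accurate sampler exact by computing its output distribution in exponential time on an exponentially
rare event. This gives perfect samplers for rapidly mixing chains and for bipartite perfect
matchings. When a counter is a program, one can enumerate its random bits and then compute the law
of the amplified sampler of \cite{JVV1986}, so expected polynomial time for programs can also be
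reached along their route. That route needs an error exponentially small in the number of random
bits, and so multiplies the cost by at least that number. It occasionally runs for exponential time,
and it is not available when the counter depends on coins of unknown bias. Our reduction has none
of these three restrictions. With an NP oracle, Bellare, Goldreich, and Petrank \cite{BGP2000}
obtain exact uniformity in bounded time from $n$-wise independent hashing, while parity constraints
have been used for almost uniform sampling \cite{CMV2014}.

\paragraph{Factories in Monte Carlo methods.} Lee, Doucet, and \L{}atuszy\'nski \cite{LDL2014} use
Bernoulli factories to sample perfectly from a Markov chain, given a valid lower bound on the
probability of moving to an atom. Their application to particle methods needs prior information
about a normalizing constant; here the normalizing constant is known only to within an exponential
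range. The size-biasing identity in Definition~\ref{def:tilt} is the one that underlies
pseudo-marginal algorithms \cite{AR2009}. Dividing by the bias of a coin goes back to
\cite{NP2005}, and our implementation is a random-walk factory of the kind studied in
\cite{Wastlund1999,MP2005}.

\paragraph{Combinatorial factories.} Dughmi, Hartline, Kleinberg, and Niazadeh \cite{DHKN2021}
sample an index $i$ with probability proportional to $e^{\lambda x_i}$, at a cost polynomial in
$\lambda$ and in the number of indices. Theorem~\ref{thm:gibbs} extends this to exponentially many
outcomes. Our plan of running a biased algorithm and repairing it with a scalar factory follows
\cite{PN2026}. Their repair is additive and its cost grows with the number of coordinates. We have
one coordinate for each outcome, so our repair is multiplicative and touches only the outcome that
was proposed.

\subsection{Organization}

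Section~\ref{sec:prelim} sets up the model. Section~\ref{sec:main} develops rejection sampling with
an unreliable envelope. Section~\ref{sec:apps} applies it to counters, to satisfiability, and to
coins. Section~\ref{sec:limits} proves the lower bounds, and Appendix~\ref{app:recip} analyzes the
one scalar factory that we use.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Weights.} We work with a finite set $\Omega$ and weights $w:\Omega\to\R_{\ge0}$, and put
$Z=\sum_vw(v)$ and $\mu=w/Z$. An integer $J\ge2$ with $1\le Z\le2^J$ is known. If
$\Omega=\{0,1\}^n$ and the nonzero weights lie in $[2^{-b},2^b]$, rescaling gives $J=n+2b$. For a
binary string $\sigma$ of length at most $n$, let $Z_\sigma$ be the total weight of the strings that
begin with $\sigma$.

\paragraph{Input model.} Each call to a black box returns a fresh independent sample from a law
that depends only on the arguments of the call. The algorithm does not know this law. It also has
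fair bits, and it flips a coin of known rational bias by comparing the bias with a uniform number
one bit at a time, which uses a geometric number of fair bits.

\paragraph{Counters.} A \emph{counter} is a black box $\Count(\sigma,\varepsilon)$ that returns a
nonnegative rational, which lies in $[(1-\varepsilon)Z_\sigma,(1+\varepsilon)Z_\sigma]$ with
probability at least $\frac34$. A \emph{rough count} is a black box whose answer lies in $[Z/2,2Z]$
with probability at least $\frac34$; a call with the empty prefix and $\varepsilon=\frac12$ is one.
We call an answer in the stated range \emph{accurate}. By Hoeffding's inequality, the median of
$O(\log(1/\eta))$ answers is inaccurate with probability at most $\eta$.

\paragraph{Tails.} A random cost $T\ge0$ has \emph{scale} $\tau$ if $\E e^{T/\tau}\le2$. Then
$\E T\le\tau$ and $\Prb[T>t]\le2e^{-t/\tau}$. An algorithm is \emph{fast} if, for every $t\ge1$, it
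halts with probability at least $1-e^{-t}$ within a time polynomial in $t$ and the input size. A
fast algorithm has polynomial expected running time. A \emph{perfect sampler} is a fast algorithm
whose output has exactly the required law.

\begin{lemma}[Composition]\label{lem:compose}
Suppose that a procedure performs a number of operations that has scale $\nu\ge1$, and that given
the past, the cost of each operation has scale $\tau$. Then the total cost has scale $O(\nu\tau)$.
\end{lemma}

\begin{proof}
Let $m\ge0$ be an integer and let $S_m$ be the cost of the first $m$ operations. Conditioning
repeatedly gives $\E e^{S_m/\tau}\le2^m$. So the total cost exceeds $2m\tau$ with probability at
most $2e^{-m/\nu}+2^me^{-2m}\le3e^{-m/\nu}$. Integrating this tail proves the claim.
\end{proof}

\paragraph{Tilting.} We will need to sample an estimator together with its size-biased version.

\begin{definition}[Tiltable estimator]\label{def:tilt}
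A \emph{tiltable estimator} of $a\ge0$ is a pair of procedures that sample nonnegative rational
random variables $X$ and $X^*$ satisfying
\begin{equation}\label{eq:tilt}
   \E[X\,\phi(X)]=a\,\E[\phi(X^*)]\qquad\text{for every function }\phi\ge0 .
\end{equation}
In particular $\E X=a$. The estimator has \emph{spread} $s$ if $\E X^*\le sa$.
\end{definition}

Three facts follow directly from \eqref{eq:tilt}.
\begin{enumerate}[label=(T\arabic*),leftmargin=3em]
\item A known rational $a$ is a tiltable estimator of itself, with $X=X^*=a$ and spread $1$.
\item A product of independent tiltable estimators is tiltable. Its tilt is the product of
  independent tilts of the factors, and the spreads multiply.
\item If $X$ takes values in $[\frac12,1]$, then $X^*$ is obtained by drawing $X$, keeping it with
  probability $X$, and otherwise drawing again. Each draw is kept with probability at least
  $\frac12$.
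\end{enumerate}

\paragraph{The reciprocal factory.} The following lemma is proved in Appendix~\ref{app:recip}.

\begin{lemma}\label{lem:recip}
There is a procedure $\Recip$ that, given a coin of unknown bias $B\ge\frac34$, outputs a bit of
mean exactly $1/(4B)$. Its number of flips has scale $O(1)$.
\end{lemma}

\section{Rejection with an unreliable envelope}\label{sec:main}

This section proves the general theorem. We assume a rough count of $Z$, a tiltable estimator
$(X_v,X_v^*)$ of spread $2$ for each weight $w(v)$, and a proposal of the following kind. On a first
reading one can take $X_v=X_v^*=w(v)$.

\begin{definition}[Random envelope]\label{def:envelope}
A \emph{random envelope} is a random seed $\omega$ together with rational numbers
$Q_\omega(v)\ge0$ satisfying $\sum_vQ_\omega(v)\le1$. It is accessed through two black boxes, each
of which draws a fresh seed on every call:
\begin{itemize}[leftmargin=1.4em]
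\item $\Propose$ returns the pair $(v,Q_\omega(v))$ with probability $Q_\omega(v)$, and returns
  $\bot$ with the remaining probability;
\item $\Evaluate(v)$ returns $Q_\omega(v)$.
\end{itemize}
The envelope has \emph{quality} $\kappa\ge1$ if
$\Prb[Q_\omega(v)\ge\mu(v)/\kappa]\ge\frac78$ for every $v$.
\end{definition}

The definition does not ask any single seed to work for all $v$. Every seed may miss a constant
fraction of the mass of $\mu$.

\subsection{Propose and clip}\label{sec:clip}

Suppose that $C$ is a random estimate of $1/Z$ and that $K$ is a large multiple of $\kappa$.
Ordinary rejection sampling would accept a proposal $(v,q)$ with probability
\[
   Y=\frac{C\,X_v}{K\,q}.
\]
Now $Y$ sometimes exceeds $1$, and we reject when it does. The probability $Q_\omega(v)$ of
proposing $v$ cancels against the denominator of $Y$. So the probability that $v$ is proposed and
kept is
\begin{equation}\label{eq:clip}
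   \frac1K\,\E\bigl[C X_v\,\one\{C X_v\le K Q_\omega(v)\}\bigr],
\end{equation}
where $C$, $X_v$, and $\omega$ are independent. Without the indicator this would be proportional to
$w(v)$. All of the bias comes from the indicator.

\subsection{The loss is a coin}\label{sec:loss}

Suppose now that $C$ is a tiltable estimator of its mean $c=\E C$. By \eqref{eq:tilt}, the
probability \eqref{eq:clip} equals
\begin{equation}\label{eq:loss}
   \frac{c\,w(v)}{K}\,B(v),
   \qquad\text{where}\quad
   B(v)=\Prb\bigl[C^*X_v^*\le K Q_\omega(v)\bigr].
\end{equation}
The number $c$ is unknown, but it does not depend on $v$, so it disappears on normalization. The
number $B(v)$ is also unknown, but it is the bias of a coin that we can flip: draw $C^*$ and
$X_v^*$, call $\Evaluate(v)$, and compare. Accepting $v$ with probability $1/(4B(v))$ then removes
the bias completely. The factory $\Recip$ does this, provided that $B(v)\ge\frac34$. This promise is
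a statement about the laws of the black boxes, so it holds on every run, however unlucky the
answers received so far.

\subsection{A normalizer that can be tilted}\label{sec:normalizer}

It remains to find $C$. The reciprocal of a rough count will not do. Tilting it by rejection takes
about $Z$ attempts, and the tilt gives enormous weight to rare underestimates. We avoid both
problems by building $1/Z$ from $J$ independent factors, each of which can change the product by a
factor of at most two.

For $j=1,\dots,J$, take a fresh median $\widehat Z_j$ of $O(\log J)$ rough counts that is inaccurate
with probability at most $1/(32J)$, and put
\begin{equation}\label{eq:gates}
   G_j=\begin{cases}\frac12&\text{if }\widehat Z_j\ge2^j,\\ 1&\text{otherwise,}\end{cases}
   \qquad\qquad C=\prod_{j=1}^{J}G_j .
\end{equation}
Each $G_j$ is tiltable by (T3), and so by (T2) we may take $C^*=\prod_jG_j^*$.

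\subsection{The algorithm}\label{sec:algorithm}

Let $\kappa$ be a known integer and put $K=128\kappa$. Every draw below is fresh.

\begin{procedure}{$\Exact$}
\noindent Repeat the following \emph{round} until it produces an output.
\begin{enumerate}[leftmargin=2em]
\item \emph{(Proposal.)} Call $\Propose$, and end the round if it returns $\bot$. Given $(v,q)$,
  draw $C$ and $X_v$ and let $Y=CX_v/(Kq)$. If $Y>1$, end the round. Otherwise go to step 2 with
  probability $Y$, and end the round with probability $1-Y$.
\item \emph{(Correction.)} Run $\Recip$. Whenever it requests a flip, draw $C^*$ and $X_v^*$, let
  $q'=\Evaluate(v)$, and answer heads if and only if $C^*X_v^*\le Kq'$. If $\Recip$ returns $1$,
  output $v$.
\end{enumerate}
\end{procedure}

\begin{theorem}[Rejection with an unreliable envelope]\label{thm:main}
Suppose that $1\le Z\le2^J$, and that we are given a rough count of $Z$, a random envelope of
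quality $\kappa$, and a tiltable estimator of spread $2$ for each weight. Then $\Exact$ halts with
probability one and outputs each $v$ with probability exactly $w(v)/Z$. The number of calls to the
envelope and to the weight estimators has scale $O(\kappa)$, and the number of rough counts has
scale $O(\kappa J\log J)$. If the black boxes are fast algorithms and $\kappa$ and $J$ are
polynomially bounded, then $\Exact$ is a perfect sampler.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

We prove one lemma about the normalizer and one about a single round.

\begin{lemma}[The normalizer]\label{lem:normalizer}
We have $c=\E C\ge31/(64Z)$ and $\Prb[C^*\le4/Z]\ge\frac{15}{16}$. The number of rough counts used
by one draw of $C$ or $C^*$ has scale $O(J\log J)$.
\end{lemma}

\begin{proof}
Let $h=\lfloor\log_2Z\rfloor$, so that $0\le h\le J$. An accurate median gives $G_j=\frac12$ when
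$j\le h-1$, because then $2^j\le Z/2$. It gives $G_j=1$ when $j\ge h+2$, because then $2^j>2Z$. So
a product of $J$ factors that all come from accurate medians lies in
\[
   [2^{-h-1},\,2^{-h+1}]\subseteq\Bigl[\frac1{2Z},\,\frac4Z\Bigr].
\]
For $C$, all medians are accurate with probability at least $\frac{31}{32}$, which gives the bound
on $c$. For $C^*$, each draw is kept with probability at least $\frac12$, so the draw that is kept
for $G_j^*$ comes from an inaccurate median with probability at most $2/(32J)$. A union bound over
$j$ gives the second claim. Each of the $J$ factors uses a number of medians that has scale $O(1)$,
so the cost follows from Lemma~\ref{lem:compose}.
\end{proof}

\begin{lemma}[One round]\label{lem:round}
If $w(v)>0$ then $B(v)\ge\frac34$. For every $v$, a round outputs $v$ with probability exactly
$c\,w(v)/(4K)$.
\end{lemma}

\begin{proof}
Let $w(v)>0$. The three inequalities
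\[
   C^*\le\frac4Z,\qquad X_v^*\le32\,w(v),\qquad Q_\omega(v)\ge\frac{\mu(v)}{\kappa}
\]
fail with probabilities at most $\frac1{16}$, $\frac1{16}$, and $\frac18$. These bounds come from
Lemma~\ref{lem:normalizer}, from Markov's inequality and the spread, and from the quality of the
envelope. When all three hold, $C^*X_v^*\le128\mu(v)\le KQ_\omega(v)$. Hence $B(v)\ge\frac34$.

Condition on the seed $\omega$ of the proposal and write $q=Q_\omega(v)$. If $q>0$, the round
reaches step 2 with $v$ with probability
\[
   q\,\E\Bigl[\frac{CX_v}{Kq}\,\one\{CX_v\le Kq\}\Bigr]
   =\frac1K\,\E\bigl[CX_v\,\one\{CX_v\le Kq\}\bigr].
\]
If $q=0$, the probability is zero and so is the right-hand side. By (T2), $CX_v$ is a tiltable
estimator of $c\,w(v)$ with tilt $C^*X_v^*$. So \eqref{eq:tilt} turns the right-hand side into
$\frac{c\,w(v)}K\,\Prb[C^*X_v^*\le Kq]$, and averaging over $\omega$ gives \eqref{eq:loss}.

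If $w(v)=0$, this probability is zero and we are done. Otherwise step 2 feeds $\Recip$ with
independent flips of bias $B(v)\ge\frac34$, which do not depend on the draws made in step 1. By
Lemma~\ref{lem:recip} it outputs $v$ with probability $1/(4B(v))$. Multiplying by \eqref{eq:loss}
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Exactness.} The rounds are independent and identically distributed. By
Lemmas~\ref{lem:normalizer} and \ref{lem:round}, each produces an output with probability
\[
   \frac{cZ}{4K}\ \ge\ \frac{31}{64\cdot512\,\kappa}\ \ge\ \frac1{1100\,\kappa},
\]
and given that it does, the output is $v$ with probability $w(v)/Z$.

\emph{Cost.} The number of rounds is geometric, with scale $O(\kappa)$. Step 1, and each flip in
step 2, uses one call to the envelope, at most one weight estimate, and at most one draw of $C$ or
$C^*$. The number of flips in step 2 has scale $O(1)$, uniformly in $v$. Lemma~\ref{lem:compose},
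applied within a round and then across rounds, gives both bounds.

\emph{Running time.} The remaining work consists of rational arithmetic on the answers and of flips
of known coins, and the number of such flips is at most a constant times the number of calls. With
probability $1-e^{-t}$, the number of calls, the running time of each call, and the number of fair
bits used are all polynomial in $t$ and the input size. On that event the total time is polynomial
as well.
\end{proof}

\section{Perfect samplers and Gibbs factories}\label{sec:apps}

Each application consists of a random envelope, a rough count, and an estimator of the weights.

\subsection{Self-reducible problems}

The envelope is the bit-by-bit walk of \cite{JVV1986}.

\begin{theorem}[Perfect sampling from approximate counting]\label{thm:counter}
Let $\Omega=\{0,1\}^n$ with $n\ge2$, and let $1\le Z\le2^J$. Suppose that we have a counter, and
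that each weight can be evaluated exactly or, more generally, has a tiltable estimator of spread
$2$. Then we can sample exactly from $\mu$. The number of calls to $\Count$ with accuracy $1/(4n)$
has scale $O(n\log n)$, the number of calls with accuracy $\frac12$ has scale $O(J\log J)$, and the
number of weight evaluations has scale $O(1)$. If the counter and the evaluations are fast and $J$
is polynomially bounded, the algorithm is a perfect sampler.
\end{theorem}

\begin{proof}
Put $\varepsilon=1/(4n)$. The seed $\omega$ assigns to every nonempty prefix $\sigma$ an independent
median $\widehat Z_\sigma$ of $O(\log n)$ calls to $\Count(\sigma,\varepsilon)$, inaccurate with
probability at most $1/(16n)$. Writing $v_{<i}$ for the first $i-1$ bits of $v$, define
\[
   Q_\omega(v)=\prod_{i=1}^{n}
   \frac{\widehat Z_{v_{<i}v_i}}{\widehat Z_{v_{<i}0}+\widehat Z_{v_{<i}1}},
\]
where a factor $0/0$ is read as $\frac12$. This is a probability distribution. The box $\Propose$
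samples it one bit at a time, and $\Evaluate$ computes the product. Each reads only $2n$ entries of
the seed, and generates them when they are needed.

Fix $v$ with $w(v)>0$. With probability at least $\frac78$ the $2n$ entries in the product are all
accurate. In that case, since $Z_{\sigma0}+Z_{\sigma1}=Z_\sigma$,
\[
   Q_\omega(v)\ \ge\ \Bigl(\frac{1-\varepsilon}{1+\varepsilon}\Bigr)^{n}
   \prod_{i=1}^{n}\frac{Z_{v_{<i}v_i}}{Z_{v_{<i}}}
   \ \ge\ (1-2\varepsilon)^n\mu(v)\ \ge\ \frac{\mu(v)}2 .
\]
So the envelope has quality $2$, and Theorem~\ref{thm:main} applies.
\end{proof}

In a self-reducible relation, as defined in \cite{JVV1986}, solutions have polynomial length and can
be recognized in polynomial time. Moreover, the solutions that extend a given prefix correspond to
the solutions of polynomially many instances that are no larger and can be computed efficiently.

\begin{corollary}\label{cor:equiv}
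For a self-reducible relation the following are equivalent:
\begin{enumerate}[label=(\alph*),leftmargin=2.2em]
\item the number of solutions has a fully polynomial randomized approximation scheme (FPRAS);
\item the solutions have a fully polynomial almost uniform generator;
\item there is a perfect sampler for the uniform distribution on the solutions of every instance
  that has a solution.
\end{enumerate}
\end{corollary}

\begin{proof}
The equivalence of (a) and (b) is the theorem of \cite{JVV1986}. Stopping a perfect sampler early,
and checking that its output is a solution, gives (b) from (c). Under (a), adding amplified
estimates for the smaller instances gives a polynomial-time counter. Theorem~\ref{thm:counter} with
$w\in\{0,1\}$ and $J=n$ then gives (c).
\end{proof}

For example, there is an FPRAS for the number of perfect matchings of any simple graph
\cite{OpenAI2026}, and one for the number of words of length $n$ accepted by a nondeterministic
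finite automaton \cite{ACJR2021}. Fixing a prefix gives another instance of the same problem in both
cases. So both have perfect samplers, by Theorem~\ref{thm:counter} and without any inspection of the
counting algorithms.

\subsection{Satisfying assignments}

The isolation argument of Valiant and Vazirani \cite{VV1986} also provides an envelope. A
\emph{solver call} returns a satisfying assignment, if there is one, of the input formula together
with parity constraints and a constant number of clauses that exclude given assignments.

\begin{corollary}\label{cor:sat}
An exactly uniform satisfying assignment of a satisfiable formula in $n\ge2$ variables can be
sampled with a number of solver calls that has scale $O(n\log^2n)$.
\end{corollary}

\begin{proof}
Let $S$ be the set of satisfying assignments, $w=\one_S$, and $J=n$. A rough count can be made with
$O(\log n)$ solver calls \cite{CMV2016}. The seed consists of a median $\widehat Z$, truncated to
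$[1,2^n]$ and inaccurate with probability at most $\frac1{16}$, and a uniform matrix
$A\in\mathbb F_2^{j\times n}$, where $j=\lceil\log_2(32\widehat Z)\rceil$. Put $Q_\omega(v)=2^{-j}$
if $v$ is the only element $v'$ of $S$ with $Av'=Av$, and $Q_\omega(v)=0$ otherwise. To propose,
draw a uniform $a\in\mathbb F_2^j$ and return the solution of $Av=a$ in $S$ if it is unique. Given
the seed, either box takes at most two solver calls. If $\widehat Z$ is accurate then
$16Z\le2^j\le128Z$, and a fixed $v\in S$ shares its image with another element of $S$ with
probability at most $Z2^{-j}\le\frac1{16}$. So the quality is $128$, and Theorem~\ref{thm:main}
applies.
\end{proof}

\subsection{Gibbs distributions from coins}

Call a nonempty family $\cF\subseteq\{0,1\}^d$ \emph{tractable} if membership can be tested in
polynomial time and there is an FPRAS for
\[
   \sum_{v\in\cF,\ v\text{ begins with }\sigma}\ \prod_iy_i^{v_i},
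\]
given a prefix $\sigma$ and positive rationals $y_i$. Bipartite perfect matchings \cite{JSV2004} and
the bases of a matroid with an independence oracle \cite{ALOV2019} are tractable.

\begin{theorem}[Gibbs factories]\label{thm:gibbs}
Let $\cF\subseteq\{0,1\}^d$ be tractable, with $d\ge2$, and suppose that we have coins of unknown
biases $x_1,\dots,x_d$.
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item Given a rational $\delta>0$ and the promise $\min_ix_i\ge\delta$, a factory outputs
  $v\in\cF$ with probability exactly proportional to $\prod_ix_i^{v_i}$.
\item Given a positive integer $\lambda$, and for every $x\in[0,1]^d$, a factory outputs $v\in\cF$
  with probability exactly proportional to $\exp(\lambda\langle x,v\rangle)$.
\end{enumerate}
For every $t\ge1$, with probability at least $1-e^{-t}$, the number of flips and the running time
are at most $\poly(d,1/\delta,t)$ in (i) and $\poly(d,\lambda,t)$ in (ii).
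\end{theorem}

\begin{proof}
Set $w=0$ outside $\cF$. In (i), decrease $\delta$ so that $1/\delta$ is an integer, and let
$w(v)=\delta^{-d}\prod_ix_i^{v_i}$ and $J=d\lceil\log_2(2/\delta)\rceil$. In (ii), let
$w(v)=e^{\lambda\langle x,v\rangle}$ and $J=d+2\lambda d$. In both cases $1\le Z\le2^J$. We verify
the hypotheses of Theorem~\ref{thm:counter}.

\emph{The counter.} Let $\varepsilon\le1$. By Chernoff's bound, polynomially many fresh flips give
positive rationals $y_i$ that, with probability at least $\frac78$, are all within a factor
$1\pm\varepsilon/(8d)$ of $x_i$ in (i) and of $e^{\lambda x_i}$ in (ii). Every term of the sum then
changes by a factor in $1\pm\varepsilon/4$. Run the FPRAS on $y$ with accuracy $\varepsilon/4$ and
confidence $\frac78$, and in (i) multiply by $\delta^{-d}$. This is a counter for $w$.

\emph{The weights in (i).} Let $m=2d/\delta$. The identity
\[
   \frac km\binom mkx_i^k(1-x_i)^{m-k}=x_i\binom{m-1}{k-1}x_i^{k-1}(1-x_i)^{m-k}
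\]
shows that $\Bin(m,x_i)/m$ is a tiltable estimator of $x_i$ with tilt $(1+\Bin(m-1,x_i))/m$. The
tilt has mean at most $x_i+1/m\le(1+\frac1{2d})x_i$. By (T1) and (T2), $w(v)$ has a tiltable
estimator of spread $e^{1/2}\le2$.

\emph{The weights in (ii).} Let $m=2\lambda d$ and $\theta=\lambda\langle x,v\rangle\le m/2$. Flip
each coin $i$ with $v_i=1$ a $\Poi(m\lambda)$ number of times. The total number $H$ of heads is
$\Poi(m\theta)$, and we put $X_v=(1+1/m)^H$. Since
\[
   \Bigl(1+\frac1m\Bigr)^{h}e^{-m\theta}\,\frac{(m\theta)^h}{h!}
   =e^{\theta}\cdot e^{-(m+1)\theta}\,\frac{((m+1)\theta)^h}{h!},
\]
$X_v$ is a tiltable estimator of $e^\theta$. Its tilt is obtained by using $\Poi((m+1)\lambda)$
flips of each coin instead, and has mean $e^{\theta+\theta/m}\le2e^\theta$. A Poisson variable with
integer mean is a sum of $\Poi(\frac12)$ variables. To draw one of those from fair bits, pick
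$k\ge0$ with probability $2^{-k-1}$, keep it with probability $1/k!$, and otherwise try again.

All of these procedures are fast, with the parameters stated in the theorem.
\end{proof}

\section{Limits}\label{sec:limits}

The first two results concern black-box reductions. The third concerns the factories of
\cite{NPS2023,PN2026}.

\subsection{The number of calls}

Here an algorithm is given $n$ and $J$, a counter, and an oracle for $w$, and we count calls of both
kinds. Part (ii) refers to the notion of uniform generator used in \cite{JVV1986}, which has a
deterministic time bound and is allowed to give up.

\begin{theorem}\label{thm:calls}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item Suppose that an algorithm samples exactly from $\mu$ with at most $t$ calls in expectation,
  for every $w$ with $1\le Z\le2^J$ and every counter for $w$. Then $t\ge n$ and
  $t\ge\min\{(J-2)/4,\,(2^n-1)/8\}$.
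\item Suppose that for every nonempty $S\subseteq\{0,1\}^n$ and every counter for $w=\one_S$, an
  algorithm makes at most $t$ calls on every run, gives up with probability at most $\frac12$, and
  otherwise outputs an exactly uniform element of $S$. Then $t\ge(2^n-1)/4$.
\end{enumerate}
\end{theorem}

\begin{proof}
The \emph{reference input} for a string $v$ is $w=\one_{\{v\}}$ with the counter that always answers
exactly. For another weight function $w'$, let $O_s$ be the box that answers each call exactly for
$w$ with probability $s$, and exactly for $w'$ otherwise. For $s\le\frac14$ it is a counter for
$w'$.

(i) On reference inputs every answer is a single bit, and the algorithm must output $v$. Fix its
internal randomness. The result is a binary decision tree with a different leaf for each of the
$2^n$ strings, so its average depth is at least $n$. Hence $t\ge n$.

Now suppose that $t\le(2^n-1)/8$, and fix $v$. On the reference input, the algorithm stops within
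$2t$ calls with probability at least $\frac12$. There is some $v'\ne v$ whose weight it queries
during the first $2t$ calls with probability at most $2t/(2^n-1)\le\frac14$. So the runs that make
at most $2t$ calls and avoid $v'$ have total probability at least $\frac14$, and they all output
$v$. Let $w'=\one_{\{v\}}+(2^J-1)\one_{\{v'\}}$, with the counter $O_{1/4}$. On this input each of
those runs occurs with at least $4^{-2t}$ times its former probability. Exactness gives
$2^{-J}\ge4^{-2t}/4$, that is, $t\ge(J-2)/4$.

(ii) Fix $v$, and choose $v'\ne v$ whose weight is queried on the reference input with probability
at most $\pi=t/(2^n-1)$. Run the algorithm with the weights $w'=\one_{\{v,v'\}}$ and the box $O_s$,
and let $D(s)$ be the probability of output $v$ minus the probability of output $v'$. Every run that
is possible for some $s$ is possible for $s=\frac14$, and so makes at most $t$ calls. Therefore $D$
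is a polynomial in $s$. It vanishes on $[0,\frac14]$, so $D(1)=0$. At $s=1$ the run agrees with the
run on the reference input unless the weight of $v'$ is queried. Thus
$0=D(1)\ge(\frac12-\pi)-\pi$, which gives $\pi\ge\frac14$.
\end{proof}

\subsection{Samplers without self-reducibility}

Now the algorithm can test membership in an unknown set $S\subseteq\{0,1\}^n$. For each $k\ge1$ it
also has a black box $A_k$ whose law is within total variation distance $2^{-k}$ of the uniform
distribution on $S$. Every call costs one unit, whatever the value of $k$.

\begin{theorem}\label{thm:noself}
Let $n\ge6$ be even and $N=2^{n/2}$. Suppose that an algorithm outputs an exactly uniform element of
$S$, for every $S$ of size $N$ and every such family $(A_k)$. Then on some input it makes more than
$N/16$ calls in expectation.
\end{theorem}

\begin{proof}
Let every $A_k$ be exactly uniform, let $V$ be the output and $T$ the number of calls, and suppose
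that $\E T\le N/16$ for every $S$. We show that $V$ is rarely one of the samples, and then that it
is rarely anything else.

\emph{Sampled outputs.} Fix $S$, an index $k$, and $v\in S$. Let $T_k$ be the number of calls to
$A_k$, and let $H_{k,v}$ be the number of them that return $v$. Modify $A_k$ so that with
probability $\varepsilon\le2^{-k}$ it returns $v$, and otherwise behaves as before. This multiplies
the probability of a run by
\[
   (1-\varepsilon)^{T_k}\Bigl(1+\frac{\varepsilon N}{1-\varepsilon}\Bigr)^{H_{k,v}}
   \ \ge\ 1-\varepsilon T_k+\varepsilon NH_{k,v}(1-\varepsilon)^{T_k}.
\]
The probability that $V=v$ must not change, so
\[
   N\,\E\bigl[\one\{V=v\}\,H_{k,v}(1-\varepsilon)^{T_k}\bigr]\le\E\bigl[\one\{V=v\}\,T_k\bigr].
\]
Let $\varepsilon\to0$ by monotone convergence, and sum over $v$ and $k$. We find that $V$ was
returned by some sampler with probability at most $\E T/N\le\frac1{16}$.

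\emph{Other outputs.} Let $S$ be a uniformly random set of size $N$, and append a membership query
for $V$ to the run. Call a string \emph{new} if it has not yet been sampled or queried. If $V$ was
never sampled, then some membership query for a new string was answered yes. Given the history, the
unrevealed part of $S$ is a uniform subset of the new strings of the appropriate size. So during the
first $N/4+1$ calls, each query for a new string is answered yes with probability at most
$N/(N^2-N/4)\le4/(3N)$. Since $N\ge8$, these probabilities add up to at most $\frac12$. Finally,
$\Prb[T>N/4]\le\frac14$. The three cases have total probability at most
$\frac1{16}+\frac12+\frac14<1$, which is a contradiction.
\end{proof}

\subsection{Maximum entropy}

A factory for a polytope $P$, in the sense of \cite{NPS2023}, outputs a vertex with mean $x$ for
every $x\in P\cap(0,1)^d$. The maximum-entropy distribution with mean $x$ has product form, so one
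might hope to obtain it from Theorem~\ref{thm:gibbs}. In that theorem, however, the coins give the
weights, whereas here they give the marginals. The difference turns out to be essential.

\begin{theorem}\label{thm:maxent}
Let $k\ge4$, and let $P$ be the perfect matching polytope of the prism $C_{2k}\times K_2$, a cubic
bipartite graph on $4k$ vertices. There is a point $x\in P$, with all coordinates in
$[\frac14,\frac12]$, such that every factory for $P$ whose output at $x$ has the maximum-entropy
distribution with mean $x$ uses at least $2^k/50$ flips in expectation at $x$.
\end{theorem}

The polytope $P$ is an affine slice of the cube. So the factory of \cite{PN2026}, whose output
distribution is unconstrained, uses only $\poly(k)$ flips at the same point.

\begin{proof}
\emph{The matchings.} For $j\in\mathbb Z_{2k}$, let $a_j$ and $b_j$ be the coordinates of the edges
from position $j$ to position $j+1$ on the two cycles, and let $r_j$ be the coordinate of the rung
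at position $j$. The polytope consists of the nonnegative solutions of
\[
   a_{j-1}+a_j+r_j=1=b_{j-1}+b_j+r_j .
\]
Hence the linear function $F=(-1)^j(a_j-b_j)$ does not depend on $j$. On perfect matchings it takes
the values $0$ and $\pm1$. There is exactly one matching $M_+$ with $F=1$ and one matching $M_-$
with $F=-1$. They use no rungs, and each cycle edge lies in exactly one of them. The perfect
matchings with $F=0$ have $a=b$, and correspond to the matchings of any size in $C_{2k}$.

Let $f_m$ be the number of matchings in a path on $m$ vertices, so that $f_0=f_1=1$ and
$f_m=f_{m-1}+f_{m-2}$. Put $f=f_{2k-2}$. The cycle has $L=f_{2k}+f$ matchings, and $f$ of them
contain a given edge. The recurrence gives $3f\le L\le4f$, $f\ge2^{k-1}$, and $f\ge f_6=13$.

\emph{Two nearby points.} Let $x$ be the mean of the uniform distribution on the $L+2$ perfect
matchings. That distribution is then the one of maximum entropy with mean $x$. Each cycle edge has
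coordinate $(f+1)/(L+2)\in[\frac14,\frac38]$, and so each rung has coordinate in
$[\frac14,\frac12]$. Put
\[
   \varepsilon=\frac2{L+2}\le\frac1{16},\qquad x'=x+2\varepsilon\,(M_+-M_-).
\]
The point $x'$ satisfies the equations of $P$ and has coordinates in $[\frac18,\frac12]$, and
$F(x')=4\varepsilon$. Let $\mathcal E$ be the event that the output has $F\ne0$. At $x$ it has
probability $\varepsilon$. At $x'$ it has probability at least $4\varepsilon$, because the mean of
$F$ is $4\varepsilon$ and $F\le1$.

\emph{Information.} Write $\kl(p,q)$ for the relative entropy between coins of biases $p$ and $q$,
and $T$ for the number of flips. The change-of-measure inequality for sequential sampling
\cite[Lemma~1]{KCG2016} gives
\[
   \E_x[T]\,\max_i\kl(x_i,x_i')\ \ge\ \kl\bigl(\Prb_x[\mathcal E],\Prb_{x'}[\mathcal E]\bigr).
\]
We use the standard bounds $(\sqrt p-\sqrt q)^2\le\kl(p,q)\le(p-q)^2/(q(1-q))$. The right-hand side
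is at least $\varepsilon$, and $\kl(x_i,x_i')\le4\varepsilon^2\cdot\frac{64}7\le37\varepsilon^2$.
Therefore $\E_x[T]\ge1/(37\varepsilon)\ge3f/74\ge2^k/50$.
\end{proof}

\appendix
\section{The reciprocal factory}\label{app:recip}

Lemma~\ref{lem:recip} could be derived from the constructions of \cite{NP2005}. The following direct
version keeps the paper self-contained and needs almost no computation.

\begin{procedure}{$\Recip$}
\begin{enumerate}[leftmargin=2em]
\item Flip the coin until the number of heads exceeds the number of tails. Let $k$ be the number of
  tails.
\item Output $1$ with probability $(2k+1)/(2k+4)$, and output $0$ otherwise.
\end{enumerate}
\end{procedure}

\begin{proof}[Proof of Lemma~\ref{lem:recip}]
\emph{Cost.} If more than $t$ flips are made, then at most half of the first $t$ are heads. Since
$B\ge\frac34$, Hoeffding's inequality bounds the probability of this by $e^{-t/8}$.

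\emph{Mean.} The number of sequences that stop with $k$ tails and $k+1$ heads is the Catalan number
$\Cat_k$. With $y=B(1-B)$, step 1 therefore produces $k$ with probability $B\Cat_ky^k$. These
probabilities add up to one, so $\sum_k\Cat_ky^k=1/B$. For $B<1$ it follows that
\[
   \sum_{k\ge0}\Cat_{k+1}y^k=\frac{1/B-1}{y}=\frac1{B^2},
\]
and for $B=1$ the two ends are both equal to $1$. Since
$\Cat_{k+1}/(4\Cat_k)=(2k+1)/(2k+4)$, the output has mean
\[
   \sum_{k\ge0}B\Cat_ky^k\cdot\frac{\Cat_{k+1}}{4\Cat_k}=\frac B4\cdot\frac1{B^2}=\frac1{4B}.
   \qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ALOV2019}
N.~Anari, K.~Liu, S.~Oveis Gharan, and C.~Vinzant.
Log-concave polynomials II: High-dimensional walks and an FPRAS for counting bases of a matroid.
In \emph{STOC}, 2019.

\bibitem{AR2009}
C.~Andrieu and G.~O. Roberts.
The pseudo-marginal approach for efficient Monte Carlo computations.
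\emph{Annals of Statistics}, 37(2), 2009.

\bibitem{ACJR2021}
M.~Arenas, L.~A. Croquevielle, R.~Jayaram, and C.~Riveros.
\#NFA admits an FPRAS: Efficient enumeration, counting, and uniform generation for logspace classes.
\emph{Journal of the ACM}, 68(6), 2021.

\bibitem{BGP2000}
M.~Bellare, O.~Goldreich, and E.~Petrank.
Uniform generation of NP-witnesses using an NP-oracle.
\emph{Information and Computation}, 163(2), 2000.

\bibitem{CMV2014}
S.~Chakraborty, K.~S. Meel, and M.~Y. Vardi.
Balancing scalability and uniformity in SAT witness generator.
In \emph{DAC}, 2014.

\bibitem{CMV2016}
S.~Chakraborty, K.~S. Meel, and M.~Y. Vardi.
Algorithmic improvements in approximate counting for probabilistic inference: From linear to
logarithmic SAT calls.
In \emph{IJCAI}, 2016.

\bibitem{DHKN2021}
S.~Dughmi, J.~Hartline, R.~Kleinberg, and R.~Niazadeh.
Bernoulli factories and black-box reductions in mechanism design.
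\emph{Journal of the ACM}, 68(2), 2021.

\bibitem{GLMP2024}
A.~G\"obel, J.~Liu, P.~Manurangsi, and M.~Pappik.
Perfect sampling from rapid mixing.
arXiv preprint, 2024.

\bibitem{GJL2019}
H.~Guo, M.~Jerrum, and J.~Liu.
Uniform sampling through the Lov\'asz local lemma.
\emph{Journal of the ACM}, 66(3), 2019.

\bibitem{JSV2004}
M.~Jerrum, A.~Sinclair, and E.~Vigoda.
A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries.
\emph{Journal of the ACM}, 51(4), 2004.

\bibitem{JVV1986}
M.~R. Jerrum, L.~G. Valiant, and V.~V. Vazirani.
Random generation of combinatorial structures from a uniform distribution.
\emph{Theoretical Computer Science}, 43, 1986.

\bibitem{KCG2016}
E.~Kaufmann, O.~Capp\'e, and A.~Garivier.
On the complexity of best-arm identification in multi-armed bandit models.
\emph{Journal of Machine Learning Research}, 17, 2016.

\bibitem{KO1994}
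M.~S. Keane and G.~L. O'Brien.
A Bernoulli factory.
\emph{ACM Transactions on Modeling and Computer Simulation}, 4(2), 1994.

\bibitem{LDL2014}
A.~Lee, A.~Doucet, and K.~\L{}atuszy\'nski.
Perfect simulation using atomic regeneration with application to sequential Monte Carlo.
arXiv:1407.5770, 2014.

\bibitem{MP2005}
E.~Mossel and Y.~Peres.
New coins from old: Computing with unknown bias.
\emph{Combinatorica}, 25(6), 2005.

\bibitem{NP2005}
\c{S}.~Nacu and Y.~Peres.
Fast simulation of new coins from old.
\emph{Annals of Applied Probability}, 15(1A), 2005.

\bibitem{NPS2023}
R.~Niazadeh, R.~Paes Leme, and J.~Schneider.
Combinatorial Bernoulli factories.
\emph{Bernoulli}, 29(2), 2023.

\bibitem{OpenAI2026}
OpenAI.
A fully polynomial randomized approximation scheme for perfect matchings in general graphs.
Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem{PN2026}
R.~Paes Leme and R.~Niazadeh.
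Combinatorial Bernoulli factories with polynomially many coins.
arXiv:2611.17223, 2026.

\bibitem{PW1996}
J.~G. Propp and D.~B. Wilson.
Exact sampling with coupled Markov chains and applications to statistical mechanics.
\emph{Random Structures \& Algorithms}, 9, 1996.

\bibitem{VV1986}
L.~G. Valiant and V.~V. Vazirani.
NP is as easy as detecting unique solutions.
\emph{Theoretical Computer Science}, 47, 1986.

\bibitem{Wastlund1999}
J.~W\"astlund.
Functions arising by coin flipping.
Technical report, KTH, Stockholm, 1999.

\end{thebibliography}

\end{document}
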